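# Every lattice of even rank is a ring of integers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every nondegenerate integral lattice of even rank is isometric to the ring of integers of a totally real number field, equipped with a form $\operatorname{Tr}(\alpha xy)$. This solves, in even rank, the problem of which lattices are ideal lattices. The previous general theorem, due to Krüskemper, gives only an ideal of a possibly non-maximal order. We also prove a local–global principle for ideal lattices over fields with a nontrivial involution. It implies that every positive definite unimodular lattice of even rank is an ideal lattice of a CM field. All results are unconditional.

## 1. Introduction

A *lattice* is a free $\mathbb Z$-module $L$ of finite rank $n>0$ with a nondegenerate symmetric bilinear form $b:L\times L\to\mathbb Z$, of any signature. An *ideal lattice* is one isometric to
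$$(J,\ \operatorname{Tr}_{K/\mathbb Q}(\alpha x\bar y)),$$
where $K$ is a number field with a possibly trivial involution, $J$ is a fractional ideal of the ring of integers $\mathcal O_K$, and $\alpha=\bar\alpha\in K^\times$.

Serre described the root system $G_2$ as the set of integers of norm 1 or 3 in $\mathbb Q(\sqrt{-3})$. Popov and Zarhin asked how far such descriptions extend, and found that the strictest versions are rare. If a root system of rank $n$ lies in a field $K$ of degree $n$ and its Weyl group lies in $K^\times\rtimes\operatorname{Aut}K$, then $n\le2$ [PZ1]. The lattice $(\mathcal O_K,\operatorname{Tr}(x\bar y))$ is similar to no even root lattice except $A_1^n$ and $A_2^{n/2}$, and it is never similar to the Leech lattice [PZ2]. In [PZ2, §1] they state the general problem: *given a lattice, decide whether it is an ideal lattice.*

### Previous results

- Over $\mathbb Q$, every nondegenerate form is $\operatorname{Tr}(\alpha xy)$ on some number field (Scharlau [Sc], Waterhouse [Wa]).
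- Every lattice is $(J,\operatorname{Tr}(\alpha xy))$ for an ideal $J$ of some order $\mathbb Z[\theta]$ (Krüskemper [Kr], building on work of Taussky). The order need not be maximal.
- For maximal orders there are constructions of particular lattices. They include $A_{p-1}$, $E_6$, $E_8$ and the Leech lattice in cyclotomic fields (see [BF, BM]), and $\mathbb Z^n$ in totally real fields [BOV].
- Martin [Ma] approximates any Euclidean lattice, in polynomial time, by an invertible ideal of a totally real order. For maximal orders his construction rests on an open conjecture about discriminants of symmetric matrices (compare [WY]).

### New results

**Theorem A.** *Let $L$ be a lattice of even rank $n$. There are infinitely many totally real number fields $K$ of degree $n$ such that*
$$L\cong(\mathcal O_K,\ \operatorname{Tr}_{K/\mathbb Q}(\alpha xy))\quad\text{for some }\alpha\in K^\times.$$

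Call $L_p=L\otimes\mathbb Z_p$ *hermitian* if it is isometric to $(J,\operatorname{Tr}(\alpha x\bar y))$, where $E$ is a quadratic étale algebra over an étale $\mathbb Q_p$-algebra $F$, the bar is its standard involution, $J$ is a fractional ideal of the maximal order of $E$, and $\alpha\in F^\times$.

**Theorem B.** *A lattice $L$ of even rank $n\ge4$ is an ideal lattice of a number field with nontrivial involution if and only if $L_p$ is hermitian for every prime $p\mid 2\det L$.*

**Corollary C.**

1. *Every root lattice of even rank and every even unimodular lattice is of the form $(\mathcal O_K,\operatorname{Tr}(\alpha xy))$ with $K$ totally real. In particular, every simply laced root system of even rank is a set $\{x\in\mathcal O_K:\operatorname{Tr}(\alpha x^2)=2\}$.*
2. *In every even dimension, each densest lattice packing is similar to such a lattice.*
3. *Every positive definite unimodular lattice of even rank is an ideal lattice of a CM field.*

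I do not settle the problem in odd rank. Section 7 gives stable and approximate versions there.

### Method

A self-adjoint endomorphism $T$ makes $L$ a $\mathbb Z[T]$-module, but making $\mathbb Z[T]$ maximal leads to the open conjecture just mentioned. We use a *skew-adjoint* $T$ instead. Then $L$ has rank two over $\mathbb Z[T^2]$.

The gain is that the number of skew $T$ with a given characteristic polynomial can be bounded essentially by its average (§5). A power-saving estimate for polynomials (§§3–4) therefore transfers to matrices. This makes $L$ a binary lattice over a ring of integers $\mathcal O_F$. Every such binary lattice is the ring of integers of a quadratic extension of $F$ (§2).

The estimate for polynomials follows the strategy of Bhargava, Shankar and Wang [BSW1], which Oller [Ol] extended to the split ADE families. We need the quadratic twists of type $D_m$ as well, and we give a direct proof.

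We use four standard results.

- **Geometric sieve** (Ekedahl; [Bh, Theorem 3.3]). If two integer polynomials in $d$ variables are coprime over $\mathbb Q$, their values share a prime factor $p>X^{1/2}$ at only $o(X^d)$ integer points of size $O(X)$.
- **Large sieve** [Se, Ch. 12]. Suppose a set of integer points in a $d$-dimensional cube of side $Y$ omits a proportion at least $\kappa>0$ of the classes modulo each prime $\ell>\ell_0$. Then it has $O_{d,\kappa,\ell_0}(Y^{d-1/2}\log Y)$ elements.
- **Hilbert irreducibility** [Se, Chs. 9, 13]. The Galois group of a separable polynomial over $\mathbb Q(T_1,\dots,T_d)$ is preserved by all integer specializations outside a set of density zero.
- **Successive minima** [Ca, Chs. V, VIII]. A Euclidean lattice of rank $m$ with minima $\lambda_i$ has a basis with $\|e_i\|\le m\lambda_i$. The minima of its dual satisfy $\lambda_i\lambda^*_{m+1-i}\asymp_m1$.

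## 2. Binary lattices over a number field

**Proposition 2.1.** *Let $F$ be a totally real field with ring of integers $\mathfrak o$. Let $M$ be a projective $\mathfrak o$-module of rank two, and $B:M\times M\to F$ a nondegenerate symmetric bilinear form. For infinitely many totally real quadratic extensions $K/F$ there is $\alpha\in K^\times$ with $(M,B)\cong(\mathcal O_K,\operatorname{Tr}_{K/F}(\alpha xy))$.*

*Proof.* **A family of ring structures.** Let $\mathfrak s$ be the fractional ideal generated by the values of $B$. For each prime $\mathfrak p$, the set $M(\mathfrak p)=\{x\in M:B(x,M)\subset\mathfrak{ps}\}$ is a proper submodule containing $\mathfrak pM$. It equals $\mathfrak pM$ outside a finite set $\Sigma$ of primes.

Write $M=\mathfrak ou\oplus\mathfrak cu'$. By the Chinese remainder theorem, choose $e=\lambda u+\lambda'u'\in M$ with $\lambda'\ne0$ and $e\notin M(\mathfrak p)$ for $\mathfrak p\in\Sigma$. Keeping its residues at $\Sigma$, change $\lambda$ so that it is a unit at the other primes dividing $\lambda'\mathfrak c^{-1}$. Now $e$ lies in no $M(\mathfrak p)$. Hence $B(e,M)=\mathfrak s$, and $M=\mathfrak oe\oplus\mathfrak aw$ for some vector $w$ and fractional ideal $\mathfrak a$.

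Put $\beta_0=B(e,e)$, $\beta_1=B(e,w)$, $\beta_2=B(w,w)$. Since $\beta_2\mathfrak a^2\subset\mathfrak s=\beta_0\mathfrak o+\beta_1\mathfrak a$, we can write $\beta_2=s_0\beta_1+t_0\beta_0$ with $s_0\in\mathfrak a^{-1}$ and $t_0\in\mathfrak a^{-2}$. For $k\in\mathfrak k=(\mathfrak{as})^{-1}$, make $M\otimes F$ an $F$-algebra with identity $e$ by setting
$$w^2=sw+te,\qquad s=s_0+k\beta_0\in\mathfrak a^{-1},\quad t=t_0-k\beta_1\in\mathfrak a^{-2}.$$
Then $M$ is a subring, denoted $M_k$, and $B(x,y)=B(e,xy)$.

The discriminant ideal of $M_k$ is $D(k)\mathfrak a^2$, where $D(k)=s^2+4t$. As a polynomial of degree at most two in $k$, $D$ has discriminant $16(\beta_1^2-\beta_0\beta_2)\neq0$. So it is separable of degree one or two.

**Maximality at one prime.** Localize at $\mathfrak p$, and rescale $w$ and $B$ so that $\mathfrak a$ and $\mathfrak s$ are trivial. Then $M_k=\mathfrak o_{\mathfrak p}[x]/(\varphi_k)$, with
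$$\varphi_k(x)=\varphi_0(x)-k(\beta_0x-\beta_1).$$
This ring fails to be a maximal order exactly when some $r\in\mathfrak o_{\mathfrak p}$ has $\varphi_k'(r)\in\mathfrak p$ and $\varphi_k(r)\in\mathfrak p^2$. That condition depends only on $k$ modulo $\mathfrak p^2$, and some $k$ avoids it:

- If $\beta_0$ is a unit, put $r_0=\beta_1/\beta_0$. Then $\varphi_k(r_0)$ is independent of $k$, while $\varphi_k'(r_0)$ is arbitrary. So $D(k)=\varphi_k'(r_0)^2-4\varphi_k(r_0)$ can be made a unit.
- Otherwise $\beta_1$ is a unit. If $k=0$ fails at $r$, take $k$ to be a uniformizer. Then $\varphi_k(x+r)$ is Eisenstein.

**Maximality at all primes.** Let $m=[F:\mathbb Q]$. Fix a compact box $\mathcal B\subset F\otimes\mathbb R$ of positive volume on which the leading term of $D$ is totally positive. Consider $k\in\mathfrak k\cap Y\mathcal B$ with $Y$ large. Then $D(k)$ is totally positive, and $Y^m\ll\mathrm N(D(k))\ll Y^{2m}$.

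For large $\mathfrak p$, failure of maximality confines $k$ to at most two classes modulo $\mathfrak p^2\mathfrak k$, and forces $\mathrm N\mathfrak p\ll Y^m$. Points of one class are at distance $\gg(\mathrm N\mathfrak p)^{2/m}$ from each other, so a class contributes $O(Y^m/\mathrm N\mathfrak p^2+1)$ points. Thus the primes of norm greater than $z$ remove $O(Y^m/z+Y^m/\log Y)$ values of $k$. The local densities are positive and are $1-O(\mathrm N\mathfrak p^{-2})$. Taking $z$ large, we find that $M_k$ is maximal for a positive proportion of $k$.

The discriminants tend to infinity in norm with $Y$. So these algebras are fields $K$, they are totally real, and infinitely many occur. Finally, the nonzero linear form $B(e,\cdot)$ equals $\operatorname{Tr}_{K/F}(\alpha\,\cdot)$ for some $\alpha\in K^\times$. ∎

## 3. An inequality

Let $m\ge3$ and write $t_+=\max(t,0)$. Let $\mathcal P$ be the compact set of $(x,y)\in\mathbb R^m\times\mathbb R^m$ such that:

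- (P1) $x$ and $y$ are nondecreasing, $x_{m+1-i}=-x_i$ and $y_{m+1-i}=-y_i$;
- (P2) $|x_i-y_i|\le1$ for all $i$;
- (P3) $\min(y_{k+1}-x_k,\ x_{k+1}-y_k)\le1$ for $1\le k<m$.

Define
$$\rho(x)=\sum_{i\le j}(x_i+x_j)_+-\sum_{i<j}(x_j-x_i),\qquad \Phi(x,y)=\sum_{i,j}(1+x_i+y_j)_++\rho(x)+\rho(y).$$

**Lemma 3.1.** *On $\mathcal P$ we have $\Phi\le m^2$. Equality implies that $x=y=0$ or $\max(x_m,y_m)=m-1$.*

*Proof.* By (P1), $2\rho(x)=\sum|x_i|-\sum_{i<j}(x_j-x_i)$. Using $t_+=t+(-t)_+$, (P1) and (P2), we get
$$\sum_{i,j}(1+x_i+y_j)_+-m^2=\sum_{i<j}(y_j-x_i-1)_+=\sum_{i<j}(x_j-y_i-1)_+.$$
Put $z_i=(x_i+y_i)/2$, $u_i=(y_i-x_i)/2$ and $\gamma_k=z_{k+1}-z_k=\gamma_{m-k}$. Since $x_iy_i\ge0$, we have $\sum(|x_i|+|y_i|)=2\sum|z_i|=2\sum_k\min(k,m-k)\gamma_k$. Therefore
$$2(\Phi-m^2)=2\sum_k\min(k,m-k)\gamma_k-\sum_{i<j}w_{ij},\tag{1}$$
where
$$w_{ij}=\min(1,\,z_j-z_i+|u_i+u_j|)+\min(1,\,z_j-z_i-|u_i+u_j|).$$
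By concavity, this expression is nonincreasing in $|u_i+u_j|$. We have $|u_i|\le\frac12$, and $u_i+u_j=0$ if $i+j=m+1$. Hence
$$w_{ij}\ge\min(2,z_j-z_i),\qquad w_{ij}=\min(2,2(z_j-z_i))\ \text{ if } i+j=m+1.$$
Condition (P3) says
$$\gamma_k\le1+|u_k+u_{k+1}|\le2.\tag{2}$$

Let $W_s$ be the sum of the $w_{ij}$ with $i<j$ and $i+j=s$. Then $W_s=W_{2m+2-s}$. Put $h=\lfloor m/2\rfloor$ and $\gamma=\gamma_h$.

For $1\le k<h$ there are $2k$ pairs with $i+j\in\{2k+1,2k+2\}$, and each has $i\le k<j$. Thus
$$W_{2k+1}+W_{2k+2}\ge2k\gamma_k.\tag{3}$$
If equality holds, the pair $(k,k+2)$ shows that $\gamma_k=2$ or $\gamma_{k+1}=0$. So if all of (3) are equalities and $\gamma>0$, then $\gamma_k=2$ for all $k<h$. The inequalities (3) and their mirror images account for all but the central terms of (1).

*Case $m=2h$.* It remains to show $W_{m+1}\ge2h\gamma$. By (2), $\gamma\le1$, so each of the $h$ terms of $W_{m+1}$ is at least $2\gamma$.

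If $\Phi=m^2$, then $w_{1m}=\min(2,4z_m)=2\gamma$. So either $z=0$, or $\gamma_k=2$ for $k<h$ and $\gamma=1$.

*Case $m=2h+1$.* It remains to show $2W_m+W_{m+1}\ge4h\gamma$. Here $u_{h+1}=0$, so $\gamma\le\frac32$ and $w_{h,h+1}\ge\min(2\gamma,\gamma+\frac12)$. The other $h-1$ terms of $W_m$ obey the same bound, because they have $z_j-z_i\ge2\gamma$. Each of the $h$ terms of $W_{m+1}$ is at least $\min(2,4\gamma)$. Hence
$$2W_m+W_{m+1}-4h\gamma\ge h\min(4\gamma,\,3-2\gamma)\ge0.$$
If $\Phi=m^2$, there are two possibilities. Either $\gamma=0$, and then $w_{1m}=0$ and $z=0$; or $\gamma=\frac32$ and $\gamma_k=2$ for $k<h$.

In both cases, $z=0$ gives $x=y=0$. The other alternative gives $z_m=m-\frac32$, and (2) with $k=m-1$ gives $|u_m|=\frac12$. Then $\max(x_m,y_m)=m-1$. ∎

## 4. Polynomials whose constant term lies in a fixed square class

For a monic irreducible $g\in\mathbb Z[t]$ of degree $m\ge2$, let $\theta$ be a root and put $F=\mathbb Q(\theta)$ and $R=\mathbb Z[\theta]$. Call $g$ *generic* if $m=2$, or if $F$ has no quadratic subfield and $\theta\notin\mathbb Q^\times F^{\times2}$.

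Fix $m\ge2$, an integer $c\ne0$ and $\eta>0$. Let $\mathcal G(X)$ be the set of generic $g$ of degree $m$ such that:

- all roots of $g$ have absolute value at most $X^2$;
- $g(0)=cq^2$ for some integer $q$;
- $[\mathcal O_F:R]$ is divisible by a prime $p>X^\eta$ with $p\nmid2g(0)$.

The first two conditions allow $O(X^{m^2})$ polynomials.

**Theorem 4.1.** *There is $\delta>0$ such that $\#\mathcal G(X)\ll X^{m^2-\delta}$.*

*Proof.* If $m=2$, write $g=t^2+at+cq^2$, with $a,q\ll X^2$. The discriminant $a^2-4cq^2$ is nonzero, is $O(X^4)$, and is divisible by $p^2$. It therefore has $O(X^{4-\eta})$ possible values. By the divisor bound for binary quadratic forms, each value comes from $O_\varepsilon(X^\varepsilon)$ pairs $(a,q)$.

From now on $m\ge3$. Constants may depend on $m$, $c$ and $\eta$.

**Step 1: two lattices attached to $g$.** Let $\tau(z)=\operatorname{Tr}_{F/\mathbb Q}(z/g'(\theta))$. By Euler's formulas, $\tau(\theta^i)=0$ for $0\le i\le m-2$, $\tau(\theta^{m-1})=1$, and $R$ is self-dual for the form $\tau(zz')$.

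Since $p$ divides the index, $R$ has a non-invertible maximal ideal $\mathfrak p$ above $p$. Fix one choice of $p$ and $\mathfrak p$ for each $g$. The dual of $\mathfrak p$ is $\mathfrak p^*=\{z:z\mathfrak p\subset R\}$. Non-invertibility gives $\mathfrak{pp}^*=\mathfrak p$. So $\mathfrak p^*\subset\mathcal O_F$, and $\mathfrak p^*/\mathfrak p$ is a plane over the field $R/\mathfrak p$.

The perfect pairing $p\,\tau(zz')\bmod p$ on this plane is the trace of a nondegenerate symmetric $R/\mathfrak p$-bilinear form. The line $R/\mathfrak p$ is isotropic. As $p$ is odd, there is a second isotropic line $I/\mathfrak p$. (This is Kneser's neighbour construction.) The $R$-module $I$ is self-dual, lies in $\mathcal O_F$, and satisfies $I\cap R=\mathfrak p$. In particular,
$$I\cap\mathbb Q=p\mathbb Z.\tag{4}$$

Put $J=\theta I+qI$, so that $\theta I\subset J\subset I$. Since $I$ agrees with $R$ away from $p$ and $p\nmid q$, we have $[I:J]=|q|$. Since $cq^2\in\theta R$, the form $c\,\tau(zz'/\theta)$ is integral on $J$. Its determinant is $\pm c^mq^2/g(0)=\pm c^{m-1}$.

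**Step 2: their successive minima.** Summing over the embeddings $\sigma:F\to\mathbb C$, define Euclidean norms on $F\otimes\mathbb R$ by
$$\|z\|^2=\sum_\sigma\frac{|\sigma z|^2}{|\sigma g'(\theta)|},\qquad \|z\|'^{\,2}=|c|\sum_\sigma\frac{|\sigma z|^2}{|\sigma(\theta g'(\theta))|}.$$
Let $\lambda_i$ be the minima of $(I,\|\cdot\|)$ and $\mu_i$ those of $(J,\|\cdot\|')$.

Each of our two bilinear forms can be written $\langle z,\iota z'\rangle$, where $\langle\ ,\ \rangle$ is the corresponding inner product and $\iota$ is an isometry. So the dual of a lattice for the form is isometric to its Euclidean dual. The determinants are bounded, and therefore
$$\lambda_i\lambda_{m+1-i}\asymp1,\qquad\mu_i\mu_{m+1-i}\asymp1.$$

We have $\|z\|\ll X\|z\|'$ and $\|\theta z\|'\ll X\|z\|$. Hence $\lambda_i\ll X\mu_i$ and $\mu_i\ll X\lambda_i$.

For $1\le k<m$, let $U$ and $U'$ be the rational spans of vectors attaining the first $k$ minima of $I$ and $J$. If $\mu_{k+1}/\lambda_k$ exceeds a large multiple of $X$, then $\theta U\subset U'$. If $\lambda_{k+1}/\mu_k$ does, then $U'\subset U$. Both cannot happen, since $g$ is irreducible.

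Thus $P(g)=((\log_X\lambda_i),(\log_X\mu_i))$ satisfies (P1)–(P3) up to errors $O(1/\log X)$. These points are bounded, so their distance from $\mathcal P$ tends to zero uniformly as $X\to\infty$. By compactness, it suffices to do the following for each $P=(x,y)\in\mathcal P$: find $\varepsilon>0$ such that the number of $g$ with $|P(g)-P|_\infty<\varepsilon$ is $O(X^{m^2-\varepsilon})$.

**Step 3: points with $\Phi(P)<m^2$.** Consider bases $(e_i)$ of $I$ and $(f_i)$ of $J$ with $\|e_i\|\le m^2\lambda_i$ and $\|f_i\|'\le m^2\mu_i$. There are at least
$$\prod_{i<j}\frac{\lambda_j}{\lambda_i}\cdot\frac{\mu_j}{\mu_i}\tag{5}$$
such pairs of bases. Indeed, start with $\|e_i\|\le m\lambda_i$, and replace $e_j$ by $e_j+\sum_{i<j}t_{ij}e_i$ with integers $0\le t_{ij}\le\lambda_j/\lambda_i$. Do the same for $J$.

Each pair gives three integer matrices
$$A=(\tau(e_ie_j)),\qquad A'=(c\,\tau(f_if_j/\theta)),\qquad C=(\tau(e_if_j)).$$
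The first two are symmetric. The entries are $O(\lambda_i\lambda_j)$, $O(\mu_i\mu_j)$ and $O(X\lambda_i\mu_j)$, respectively.

Let $\Theta$ be the matrix of multiplication by $\theta$ in the basis $(e_i)$, and let $H$ express $(f_j)$ in that basis. Then $C=AH$ and $A'=cH^{\mathsf T}A\Theta^{-1}H$, so
$$\Theta=c\,A^{-1}CA'^{-1}C^{\mathsf T}.\tag{6}$$
Thus $(A,A',C)$ determines $g$. It also determines the pair of bases up to sign, since an isometry of $\tau(zz')$ commuting with $\theta$ is multiplication by some $u\in F$ with $u^2=1$.

Divide the number of possible triples by (5). The number of $g$ with $P(g)$ within $\varepsilon$ of $P$ is $O(X^{\Phi(P)+O(\varepsilon)})$. This suffices if $\Phi(P)<m^2$. By Lemma 3.1, two cases remain.

**Step 4: points with $\max(x_m,y_m)=m-1$.** Suppose $x_1=-(m-1)$, and let $z$ be a shortest nonzero vector of $I$. The integers $\tau(\theta^iz^2)$ satisfy
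$$|\tau(\theta^iz^2)|\le X^{2i}\|z\|^2\le X^{2(i-m+1)+2\varepsilon}.$$
For $\varepsilon<1$ they vanish when $i\le m-2$. The orthogonal complement of $1,\dots,\theta^{m-2}$ is $\mathbb Q$. So $z^2\in\mathbb Q$, and $|z^2|=|\tau(\theta^{m-1}z^2)|\le X^{2\varepsilon}$. Since $g$ is generic, $z\in\mathbb Q$. Now (4) gives $p\le X^\varepsilon$, which is impossible for $\varepsilon<\eta$.

If $y_1=-(m-1)$, the same argument in $J$ gives $z^2/\theta\in\mathbb Q^\times$, contrary to genericity. So no $g$ occurs near these points.

**Step 5: the point $P=0$.** There are $O(X^{O(\varepsilon)})$ choices of $(A,A')$, and the entries of $C$ are $O(X^{1+2\varepsilon})$. Fix $(A,A')$. We sieve $C$.

Let $z\in I$ have coordinate vector $\zeta$, and put $h_\zeta(t)=\zeta^{\mathsf T}A\operatorname{adj}(t-\Theta)\zeta\in\mathbb Z[t]$. Then
$$h_\zeta(t)=\sum_\sigma\sigma(z)^2\,\frac{g(t)}{(t-\sigma\theta)\,g'(\sigma\theta)},$$
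so $h_\zeta(\theta)=z^2$. Let $\ell\nmid2c$ be a prime, and $r\in\mathbb F_\ell$ a simple root of $g$ modulo $\ell$. The localization of $R$ at $(\ell,\theta-r)$ is a discrete valuation ring. So the homomorphism $R\to\mathbb F_\ell$ given by $\theta\mapsto r$ extends to $\mathcal O_F$, which contains $z$. Hence $C\bmod\ell$ has the following property, with $\Theta$ defined by (6):

$(*)$ For every simple eigenvalue $r\in\mathbb F_\ell$ of $\Theta$ and every $\zeta\in\mathbb F_\ell^m$, the value $h_\zeta(r)$ is a square.

We claim that for large $\ell$, a proportion $\gg_m1$ of the matrices $C$ over $\mathbb F_\ell$ violate $(*)$. The property is invariant under changes of the two bases, so take $A=\operatorname{diag}(a_i)$ and $A'=\operatorname{diag}(a_i')$. For $C=\operatorname{diag}(\xi_i)$, the eigenvalues of $\Theta$ are $r_i=c\xi_i^2/(a_ia_i')$. For the first basis vector $\zeta$ we get
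$$h_\zeta(r_1)=a_1\prod_{j>1}(r_1-r_j).$$
If $r_1\ne0$, then $r_1-r_m$ lies in each nonzero square class for $\ell/2+O(1)$ values of $\xi_m$. So there are $\gg\ell^m$ diagonal violators with the $r_i$ distinct and nonzero.

The group $\mathrm O(A)\times\mathrm O(A')$ has order $\gg\ell^{m(m-1)}$ and preserves violation. An element taking one of these violators to a diagonal matrix is a pair of monomial orthogonal matrices, and there are $O_m(1)$ such pairs. So there are $\gg\ell^{m^2}$ violators, as claimed.

By the large sieve, the total number of triples $(A,A',C)$ is $O(X^{m^2-1/2+O(\varepsilon)})$. This suffices for small $\varepsilon$. ∎

## 5. Skew-adjoint endomorphisms

Let $L$ have rank $n=2m\ge4$, and put $V=L\otimes\mathbb Q$. The group
$$\mathfrak g=\{T\in\operatorname{End}(L):b(Tx,y)=-b(x,Ty)\}$$
is free of rank $d=m(2m-1)$. For $T\in\mathfrak g$ we have $\det(t-T)=g_T(t^2)$, with $g_T$ monic of degree $m$. By Cayley–Hamilton, $g_T(T^2)=0$.

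The product $\det L\cdot\det T$ is the square of a Pfaffian. Therefore
$$g_T(0)=cq^2,\qquad q\in\mathbb Z,\tag{7}$$
where $c$ is the signed squarefree part of $\det L$.

Fix $v\in L$ with $b(v,v)\ne0$. Define two integer polynomials on $\mathfrak g$:
$$\Delta(T)=\operatorname{disc}g_T,\qquad N(T)=\det(v,Tv,\dots,T^{n-1}v).$$

**Lemma 5.1.** *Over $\mathbb C$, the polynomial $\Delta$ is squarefree and coprime to $N$. For $T\in\mathfrak g$ outside a set of density zero, $g_T$ is generic and $g_T(t^2)$ is irreducible.*

*Proof.* Write $V_{\mathbb C}=U\oplus U^*$ with both summands isotropic. Each $Z\in\operatorname{End}U$ gives a skew operator $Z\oplus(-Z^{\mathsf T})$. The diagonal matrices $Z=\operatorname{diag}(t_i)$ give a Cartan subalgebra $\mathfrak t$, whose conjugates are dense. On it, $\Delta=\prod_{i<j}(t_i^2-t_j^2)^2$.

An irreducible factor $Q$ of $\Delta$ is invariant under $\mathrm{SO}(V_{\mathbb C})$, because this group is connected and has no nontrivial characters. So $Q|_{\mathfrak t}$ is nonconstant and vanishes on a root hyperplane. By invariance under the reflection, it vanishes there to order at least two. Hence $Q^2\nmid\Delta$.

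Choose coordinates so that this hyperplane is $t_1=t_2$. Let $Z$ have one Jordan block of size two and otherwise general eigenvalues, and put $T=Z\oplus(-Z^{\mathsf T})$. Then $Q(T)=0$, since the semisimple part of $T$ lies in the closure of its orbit. Also $T$ has a cyclic vector, which can be taken anisotropic and scaled to have the same norm as $v$. By Witt's theorem, some conjugate of $T$ has $N\ne0$. Hence $Q\nmid N$.

The closure of $\{(\gamma s\gamma^{-1},s):\gamma\in\mathrm{SO}(V_{\mathbb C}),\,s\in\mathfrak t\}$ is irreducible, dominates $\mathfrak g_{\mathbb C}$, and is stable under the Weyl group acting on the second factor. So the Galois group of the generic polynomial $\det(t-T)$ contains all permutations and even sign changes of the $t_i$. By Hilbert irreducibility, the same holds over $\mathbb Q$ outside a set of density zero.

For such $T$, the polynomial $g_T(t^2)$ is irreducible and $g_T$ has group $S_m$. Let $m\ge3$. Then $F$ has no quadratic subfield. If $\theta\in\mathbb Q^\times F^{\times2}$, then $t_1t_2$ lies in the splitting field of $g_T$. This is impossible, since changing the signs of $t_1$ and $t_3$ fixes that field and negates $t_1t_2$. ∎

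By the lemma, the loci $\Delta=\nabla\Delta=0$ and $\Delta=N=0$ have codimension at least two. So the proportion of $T\bmod p^2$ with
$$p^2\mid\Delta(T)\quad\text{or}\quad p\mid\gcd(\Delta(T),N(T))$$
is $O(p^{-2})$. Fix a finite set $S$ of primes, containing those dividing $2\det L$, such that this proportion is less than 1 for $p\notin S$.

**Proposition 5.2.** *Let $U_p\subset\mathfrak g\otimes\mathbb Z_p$ (for $p\in S$) and $\Omega\subset\mathfrak g\otimes\mathbb R$ be nonempty open sets. There is $T\in\mathfrak g$, lying in every $U_p$ and in $\mathbb R_{>0}\Omega$, such that $g_T(t^2)$ is irreducible and the order $\mathbb Z[T^2]$ is maximal at every $p\notin S$.*

*Proof.* Shrink each $U_p$ to a congruence class on which $N$ has constant finite valuation. Shrink and rescale $\Omega$ to a closed ball on which $N\neq0$ and all eigenvalues have absolute value at most 1. Let $\mathcal T(X)$ be the set of $T\in\mathfrak g\cap X\Omega$ such that:

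- $T\in U_p$ for $p\in S$;
- $g_T$ is generic and $g_T(t^2)$ is irreducible;
- no prime $p\notin S$ divides both $\Delta(T)$ and $N(T)$;
- $p^2\nmid\Delta(T)$ for all $p\notin S$ with $p\le X^{1/2}$.

The congruence conditions at $S$ and at the primes up to $z$ have density bounded below independently of $z$. The primes in $(z,X^{1/2}]$ remove $O(X^d/z)$ elements. By the geometric sieve and Lemma 5.1, the remaining conditions remove $o(X^d)$. Hence
$$\#\mathcal T(X)\gg X^d.\tag{8}$$

**Claim.** For every $g$, the number of $T\in\mathcal T(X)$ with $g_T=g$ is $O_\varepsilon(X^{m(m-1)+\varepsilon})$.

For $1\le k\le m-1$, the integer $h_k=b(v,T^{2k}v)$ is $O(X^{2k})$. This leaves $O(X^{m(m-1)})$ choices of $(h_k)$. We fix one, and show that $O(X^\varepsilon)$ operators remain.

The data $g$ and $(h_k)$ determine all the numbers $b(T^iv,T^jv)=(-1)^ib(v,T^{i+j}v)$, since these vanish for odd $i+j$. So they determine a form on $E=\mathbb Q[t]/(g(t^2))$ for which
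$$\phi_T:V\to E,\qquad T^iv\mapsto t^i,$$
is an isometry. The lattice $\Lambda=\phi_T(L)$ is stable under $t$. It contains $\Lambda_0=\mathbb Z[t]/(g(t^2))$ with index $\nu=|N(T)|\ll X^{O(1)}$. The data determine $\nu$, because $\nu^2=\det\Lambda_0/\det L$.

We count the possible $\Lambda$ one prime at a time. If $p\nmid\nu$, then $\Lambda_p=\Lambda_{0,p}$. If $p\in S$, then $\operatorname{ord}_p\nu$ is bounded, so there are $O(1)$ choices.

Suppose $p\mid\nu$ and $p\notin S$. Then $p\nmid\operatorname{disc}g$, so $\mathbb Z_p[t^2]$ is a product of at most $m$ unramified discrete valuation rings. Accordingly $\Lambda_p$ is an orthogonal sum of traces of unimodular binary lattices over these rings. As $p$ is odd, an anisotropic plane contains at most one unimodular lattice. In a hyperbolic plane, the unimodular lattices are $\langle p^je,p^{-j}f\rangle$ for $j\in\mathbb Z$, where $e,f$ is a fixed hyperbolic basis. The lattices with parameters $j$ and $j'$ intersect in a sublattice of index at least $p^{|j-j'|}$. So at most $1+\operatorname{ord}_p\nu$ values of $j$ occur in each factor.

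Altogether there are $\ll\prod_p(1+\operatorname{ord}_p\nu)^m\ll X^\varepsilon$ choices of $\Lambda$.

Finally, suppose $T$ and $T'$ give the same $\Lambda$. Then $\gamma=\phi_{T'}^{-1}\phi_T$ lies in $\mathrm{GL}(L)$, and $T'=\gamma T\gamma^{-1}$. The map $\gamma$ sends $(T/X)^iv$ to $(T'/X)^iv$. Since $\Omega$ is compact and $N\ne0$ on it, $\gamma$ has bounded entries. So there are $O(1)$ such $T'$. This proves the claim.

Now let $T\in\mathcal T(X)$, and suppose $\mathbb Z[T^2]$ is not maximal at some $p\notin S$. Then $p^2\mid\Delta(T)$, so $p>X^{1/2}$ and $p\nmid N(T)$. Thus $T\bmod p$ has a cyclic vector, and its kernel has dimension at most one. That kernel is the radical of the alternating form $b(Tx,y)$, so it has even dimension. Hence $p\nmid\det T=g_T(0)$.

Together with (7), this shows that $g_T\in\mathcal G(X)$ for $\eta=\frac12$. By Theorem 4.1 and the claim, the number of such $T$ is
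$$\ll X^{m^2-\delta}\cdot X^{m(m-1)+\varepsilon}=X^{d-\delta+\varepsilon}.$$
Take $\varepsilon<\delta$ and compare with (8). ∎

## 6. Proofs of the main results

### Proof of Theorem A

For $n=2$, apply Proposition 2.1 with $F=\mathbb Q$. Let $n=2m\ge4$ and $p\in S$.

Every $\mathbb Z_p$-lattice is an orthogonal sum of lattices of rank at most two [OM, §91C]. Pairing the summands of rank one, we write $L_p$ as an orthogonal sum of $m$ binary lattices. On the $i$-th summand choose a nonzero skew endomorphism $T_i$. Its square is a nonzero scalar $r_i$, and after rescaling the $r_i$ are distinct.

For $T$ near $\bigoplus T_i$, the polynomial $g_T$ has distinct roots $r_i(T)\in\mathbb Q_p$ depending continuously on $T$. The idempotents
$$\prod_{j\ne i}\frac{T^2-r_j(T)}{r_i(T)-r_j(T)}$$
span the maximal order of $\mathbb Q_p[T^2]$. They are close to the projections onto the summands, so they lie in the open set $\operatorname{End}(L_p)$. This gives a nonempty open set $U_p$ on which that maximal order preserves $L_p$. The same construction over $\mathbb R$ gives a nonempty open set $\Omega$ on which $g_T$ has only real roots.

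Take $T$ from Proposition 5.2. Then $F=\mathbb Q[T^2]$ is a totally real field of degree $m$. Its ring of integers preserves $L_p$ for every $p$, so $L$ is a projective $\mathcal O_F$-module of rank two. The elements of $F$ are self-adjoint, so $b=\operatorname{Tr}_{F/\mathbb Q}\circ B$ for a nondegenerate symmetric $F$-bilinear form $B$. Apply Proposition 2.1 to $(L,B)$ and take traces to $\mathbb Q$. ∎

### Proof of Theorem B

Necessity follows by completion. For sufficiency we use the following observation.

(†) Let $M$ be a unimodular binary lattice over a complete discrete valuation ring $\mathfrak o$ of odd residue characteristic. Its skew endomorphisms are the multiples of a single $j$, and $j^2\in\mathfrak o^\times$. Thus $\mathfrak o[j]$ is a maximal order preserving $M$.

This is seen in an orthogonal basis. It shows that $L_p$ is also hermitian when $p\nmid2\det L$.

For $p\in S$, let $U_p$ be the set of $T\in\mathfrak g\otimes\mathbb Z_p$ with separable characteristic polynomial such that the maximal order of $\mathbb Q_p[T]$ preserves $L_p$. It is nonempty: in a hermitian structure, take multiplication by a general integral element $\xi$ with $\bar\xi=-\xi$.

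It is also open. Let $T_0\in U_p$. For $T$ near $T_0$, the implicit function theorem gives an element of $\mathbb Q_p[T]$, near $T_0$, that is a root of the characteristic polynomial of $T_0$. This defines an isomorphism $\mathbb Q_p[T_0]\to\mathbb Q_p[T]$ close to the identity. It therefore carries a basis of the maximal order into $\operatorname{End}(L_p)$.

Take $T$ from Proposition 5.2. Then $E=\mathbb Q[T]$ is a field of degree $n$, with involution $T\mapsto-T$ and fixed field $F=\mathbb Q[T^2]$. For $p\in S$, the ring $\mathcal O_E$ preserves $L_p$ by construction.

For $p\notin S$, the lattice $L_p$ is a self-dual $\mathcal O_F\otimes\mathbb Z_p$-module. Write $b=\operatorname{Tr}_{F/\mathbb Q}\circ B$. Each local component of $L_p$ is unimodular for $B$ scaled by a generator of the different. By (†), $\mathcal O_E$ again preserves $L_p$.

So $L$ is a fractional ideal of $E$. Since the involution is the adjoint, $b(x,y)=b(x\bar y,1)=\operatorname{Tr}(\alpha x\bar y)$ for some $\alpha\in E^\times$. Symmetry gives $\bar\alpha=\alpha$. ∎

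### Proof of Corollary C

Even unimodular lattices have even rank, so (1) follows from Theorem A. So does (2), because extreme quadratic forms are proportional to integral ones (Korkine–Zolotarev).

For (3), the rank two case is $\mathbb Z[i]$. Let $n\ge4$. If $L$ is even, then $L_2$ is an orthogonal sum of copies of $\mathbb Z_2\times\mathbb Z_2$ and $\mathbb Z_2[\zeta_3]$, each with the form $\operatorname{Tr}(x\bar y)$ [OM, §93]. If $L$ is odd, it lies in the genus of $\mathbb Z^n$, so $L_2$ is a sum of copies of $(\mathbb Z_2[i],\frac12\operatorname{Tr}(x\bar y))$. Thus Theorem B applies. Positive definiteness forces the involution to be complex conjugation in every embedding, so the field is CM. ∎

## 7. Odd rank

A field of odd prime degree has no subfield over which the method could work. If $L$ has odd rank, Theorem A applies to $L\perp\langle1\rangle$, so $L$ is an orthogonal summand of corank one in a ring of integers. An approximate statement also holds in every rank.

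**Proposition 7.1.** *For every $n\ge2$, the fractional ideals of totally real fields of degree $n$, with the form $\operatorname{Tr}(xy)$, are dense in the space of similarity classes of $n$-dimensional Euclidean lattices.*

*Proof.* Call a real symmetric form on $\mathbb Z^k$ *Hankel* if its Gram matrix in some basis $v_0,\dots,v_{k-1}$ has the shape $(h_{i+j})$. We first show that Hankel forms are dense among positive definite forms. This is trivial for $k\le2$.

Let $q$ be a positive definite form on $\mathbb Z^k\oplus\mathbb Ze$. By induction we may assume it is Hankel on $\mathbb Z^k$. The orthogonal complement of $v_0,\dots,v_{k-2}$ in $\mathbb R^k$ is spanned by a vector $v_{k-1}+\sum_{j\le k-2}c_jv_j$. The orthogonality relations determine $h_{k-1},\dots,h_{2k-3}$ continuously from the $c_j$ and $h_0,\dots,h_{k-2}$. So after a small perturbation, $1,c_0,\dots,c_{k-2}$ are linearly independent over $\mathbb Q$.

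By Kronecker's theorem, the map $x\mapsto(q(x,v_i))_{i\le k-2}$ then sends $\mathbb Z^k$ to a dense subgroup of $\mathbb R^{k-1}$. Choose $v_k\in e+\mathbb Z^k$ with $q(v_k,v_i)$ close to $h_{k+i}$ for $i\le k-2$. A small change of the values $q(e,v_i)$ makes these equalities exact, and the form is then Hankel.

By Gauss quadrature, a positive definite Hankel form of rank $n$ is the form $\sum_{i=1}^nw_iP(r_i)^2$ on integer polynomials $P$ of degree less than $n$, with distinct real $r_i$ and all $w_i>0$.

An integral binary form $f$ of degree $n$ defines a ring $R_f$ of rank $n$. By [BSW2, Theorem 2 and the remark on local conditions after Theorem 6], every nonempty open cone of real binary forms contains irreducible integral $f$ with $R_f$ maximal. Take such an $f$ with roots close to the $r_i$, and let $\theta$ be a root.

The module $J=\mathbb Z+\mathbb Z\theta+\dots+\mathbb Z\theta^{n-1}$ is a fractional ideal of $R_f$ [Wo]. Choose $\beta\in\mathbb Q(\theta)$ whose conjugates are close to the $\sqrt{w_i}$. Then $\beta J$ approximates the given lattice. ∎

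I expect Theorem A to hold in odd rank as well.

## References

[BF] E. Bayer-Fluckiger, *Lattices and number fields*, Contemp. Math. 241 (1999), 69–84.

[BM] E. Bayer-Fluckiger, J. Martinet, *Formes quadratiques liées aux algèbres semi-simples*, J. reine angew. Math. 451 (1994).

[BOV] E. Bayer-Fluckiger, F. Oggier, E. Viterbo, *New algebraic constructions of rotated $\mathbb Z^n$-lattice constellations for the Rayleigh fading channel*, IEEE Trans. Inform. Theory 50 (2004).

[Bh] M. Bhargava, *The geometric sieve and the density of squarefree values of invariant polynomials*, arXiv:1402.0031.

[BSW1] M. Bhargava, A. Shankar, X. Wang, *Squarefree values of polynomial discriminants I*, Invent. Math. 228 (2022).

[BSW2] M. Bhargava, A. Shankar, X. Wang, *Squarefree values of polynomial discriminants II*, arXiv:2207.05592.

[Ca] J. W. S. Cassels, *An Introduction to the Geometry of Numbers*, Springer, 1959.

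[Kr] M. Krüskemper, *Algebraic construction of bilinear forms over $\mathbb Z$*, Publ. Math. Besançon, Théorie des nombres, 1996/97–1997/98.

[Ma] D. E. Martin, *NP-hardness of ideal lattice problems*, arXiv:2609.15813.

[Ol] M. Oller, *The density of ADE families of curves having squarefree discriminant*, arXiv:2306.05961.

[OM] O. T. O'Meara, *Introduction to Quadratic Forms*, Springer, 1963.

[PZ1] V. L. Popov, Yu. G. Zarhin, *Root systems in number fields*, Indiana Univ. Math. J. 70 (2021), 285–300.

[PZ2] V. L. Popov, Yu. G. Zarhin, *Root lattices in number fields*, Bull. Math. Sci. (2020), arXiv:2002.04641.

[Sc] W. Scharlau, *On trace forms of algebraic number fields*, Math. Z. 196 (1987).

[Se] J.-P. Serre, *Lectures on the Mordell–Weil Theorem*, Vieweg, 1989.

[Wa] W. C. Waterhouse, *Scaled trace forms over number fields*, Arch. Math. 47 (1986).

[Wo] M. M. Wood, *Rings and ideals parameterized by binary $n$-ic forms*, J. London Math. Soc. 83 (2011).

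[WY] W. Wang, T. Yu, *Square-free discriminants of matrices and the generalized spectral characterizations of graphs*, arXiv:1608.01144.
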